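\documentclass[a4paper,11pt]{report}
\usepackage{amssymb,amsthm,amsmath}

\title{The Nonstationary Ideal and Definable Counterexamples to $\mathsf{CH}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{Fact}[thm]{Fact}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Question}{Question}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\NS}{\mathrm{NS}_{\omega_1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\forceP}{\mathbb{P}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\tU}{\mathcal{U}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\bdelta}{\boldsymbol{\delta}}

\begin{document}
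\maketitle

\begin{abstract}
Assuming that $M_{\omega+1}^{\#}$ exists, we construct a model of $\ZFC$ in which $\NS$ is $\aleph_2$-saturated, $\AD$ holds in $L(\R)$, and $L(\R)$ contains no counterexample to $\CH$: we have $\Theta^{L(\R)}<\omega_2$, and every set of reals in $L(\R)$ is a union of $\aleph_1$ Borel sets. In particular $\bdelta^1_2<\omega_2$, which answers a question of Woodin. The main tool is a covering theorem for semiproper forcing over mice. It implies that, over a suitable ground model, Shelah's forcing for the saturation of $\NS$ preserves the theory of $L(\R)$ with real and ordinal parameters.
\end{abstract}

\section*{Introduction}

The nonstationary ideal $\NS$ is \emph{saturated} if the Boolean algebra $P(\omega_1)/\NS$ has no antichain of size $\aleph_2$. J.~Steel and R.~Van Wesep \cite{SVW} obtained this property by forcing over a model of determinacy. M.~Foreman, M.~Magidor and S.~Shelah \cite{FMS} derived it from Martin's Maximum, and Shelah \cite{Sh} forced it from one Woodin cardinal. Whether it is compatible with $\CH$ is a long-standing problem. This problem motivates S.~Hoffelner's thesis \cite{Ho}, and it is the last question asked there.

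The main evidence for a negative answer is a theorem of W.~H.~Woodin \cite[Theorem 3.17]{W}: if $\NS$ is saturated and $P(\omega_1)^{\#}$ exists, for instance because there is a measurable cardinal, then $\bdelta^1_2=\omega_2$. Here $\bdelta^1_n$ is the supremum of the lengths of the $\boldsymbol{\Delta}^1_n$ prewellorders of the reals. So in the presence of large cardinals saturation refutes $\CH$, and it does so by means of simply definable objects. Definable failures of $\CH$ were studied systematically by Foreman and Magidor \cite{FM}. A standard measure for them is $\Theta^{L(\R)}$, the supremum of the lengths of all prewellorders of the reals in $L(\R)$.

Saturation alone does not give $\bdelta^1_2=\omega_2$ (see \cite[Section 3.1]{W}). The counterexamples arise at the level of one Woodin cardinal, where projective determinacy fails. At this level saturation is even compatible with a projective wellorder of the reals \cite{Ho,FH,Ho2}. On the other hand, the familiar models of saturation with $\AD^{L(\R)}$, which come from Martin's Maximum or from forcing over models of determinacy, satisfy $\bdelta^1_2=\omega_2$. Woodin asked whether this is necessary \cite[Chapter 11]{W}: if $\NS$ is saturated and $\AD$ holds in $L(\R)$, must $\bdelta^1_2=\omega_2$? A positive answer would replace the measurable cardinal in his theorem by a hypothesis on definable sets of reals.

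We show that the answer is negative, and that one cannot even find a counterexample to $\CH$ anywhere else in $L(\R)$.

\begin{thm}\label{main}
Assume that $M_{\omega+1}^{\#}$ exists. Then there are an inner model $K$ of $\ZFC+\CH$ and a semiproper generic extension $W$ of $K$ such that the following hold.
\begin{enumerate}
\item In $W$, $\NS$ is saturated and $\AD$ holds in $L(\R)$.
\item There is an elementary embedding $j:L(\R)^K\to L(\R)^W$ which is the identity on the ordinals.
\item In $W$ we have $\bdelta^1_2<\Theta^{L(\R)}<\omega_2$, and every set of reals in $L(\R)$ is a union of $\aleph_1$ Borel sets.
\end{enumerate}
\end{thm}

We do not obtain $\CH$ itself, and that problem remains open. What Theorem~\ref{main} settles is its definable version for $L(\R)$.

The forcing is Shelah's, so all the work goes into controlling the reals which it adds. For proper forcing such control is available. Under large cardinals proper forcing does not change $\Theta^{L(\R)}$ \cite{FM}, and the embedding theorem of I.~Neeman and J.~Zapletal \cite{NZ} provides an embedding as in item 2. Woodin's theorem shows that both results fail for semiproper forcing in general; explicit forcings which preserve $\omega_1$ and increase $\bdelta^1_2$ can be found in \cite{KLZ,CS,DV}. We prove that both results do hold for semiproper forcing in a mouse, up to the first cardinal which is Woodin in its own constructible closure. This is just far enough to carry out Shelah's iteration. The reason is the following covering theorem.

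\begin{thm}\label{covering}
Let $M$ be a mouse which satisfies $\ZFC$ and has a measurable cardinal above a Woodin cardinal. Let $\delta$ be the least cardinal of $M$ which is Woodin in $L(M|\delta)$. Suppose that $\forceP\in M|\delta$ is semiproper in $M$, that $G\subset\forceP$ is $M$-generic, and that $T\in M$ is a tree on $\omega\times\mu$ for some ordinal $\mu$. Then for every real $y\in p[T]\cap M[G]$ there is a tree $U\in M$ on $\omega\times\omega$ such that
$$y\in p[U]\qquad\text{and}\qquad M\models p[U]\subset p[T].$$
\end{thm}

Its proof starts from an obstacle described at the end of \cite{Ho}. Countable hulls which collapse to well understood mice are useful for proper forcing, but a semigeneric condition lets such a hull acquire new ground model elements. We show that for a pointwise definable hull this growth is limited: the enlarged hull embeds into an iterate of the original one. Below $\delta$ these iterates form a $\boldsymbol{\Sigma}^1_2$ set, however many large cardinals $M$ has above $\delta$.

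Several ingredients have a history. Iterates of countable mice were used to bound $\bdelta^1_2$ by Steel and P.~Welch \cite{SW}, and our use of them is modelled on G.~Hjorth's boundedness lemma \cite{Hj} for iterations at the level of one Woodin cardinal. Comparing the hull of a least counterexample is a standard device, which is used in \cite[Sections 1.2 and 2.3]{Ho} to find stationarily many hulls that condense. The bounded norms of Lemma~\ref{norm} go back to Steel \cite{St1}.

The paper is organized as follows. The first chapter collects the tools, with the required inner model theory stated as a list of properties. Theorem~\ref{covering} is proved in the second chapter and Theorem~\ref{main} in the third.

\tableofcontents

\chapter{Preliminaries}

Reals are elements of $\omega^\omega$. For a tree $T$ on $\omega\times\mu$ we let $p[T]$ be the set of reals $y$ such that $(y,f)$ is a branch through $T$ for some $f\in\mu^\omega$. The statements ``$y\in p[T]$'' and ``$p[T]\cap p[S]=\emptyset$'' concern the wellfoundedness of a tree. They are therefore absolute for transitive models of $\ZFC^-$, the theory $\ZFC$ with Collection and without the power set axiom.

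\section{Semiproperness and the saturation of $\NS$}

\begin{Definition}
Let $\forceP$ be a partial order and let $Y\prec H_\lambda$ be countable with $\forceP\in Y$. A condition $q$ is $(Y,\forceP)$-semigeneric if $q\Vdash\dot\alpha\in\check Y$ for every name $\dot\alpha\in Y$ for an element of $\check\omega_1$. We call $\forceP$ semiproper if for every sufficiently large regular $\lambda$ there is a club $C\subset[H_\lambda]^\omega$ such that, for all $Y\in C$, every $r\in\forceP\cap Y$ has a $(Y,\forceP)$-semigeneric extension.
\end{Definition}

Semiproper forcing preserves $\omega_1$. It suffices to check the definition for one regular $\lambda$ with $P(\forceP)\in H_\lambda$, so semiproperness is a local property. We use Shelah's theorem \cite{Sh} in the form in which it is proved in \cite[Section 1.3]{Ho}; see also \cite[Theorem 2.64]{W}.

\begin{thm}[Shelah]\label{shelah}
Let $\delta$ be a Woodin cardinal. After adding a Cohen subset of $\delta$, which does not change $V_\delta$, there is an RCS-iteration $(\forceP_\gamma:\gamma\le\delta)$ with the following properties.
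\begin{enumerate}
\item Every $\forceP_\gamma$ is semiproper, and $\forceP_\gamma\in V_\delta$ for $\gamma<\delta$.
\item $\forceP_\delta$ has the $\delta$-cc and is the direct limit of the earlier stages. Hence every real which it adds is added by some $\forceP_\gamma$ with $\gamma<\delta$.
\item $\forceP_\delta$ forces that $\delta=\aleph_2$ and that $\NS$ is saturated.
\end{enumerate}
\end{thm}

\section{Mice}

Premice are those of \cite{MS} and \cite{St2}. We write $\mP|\eta$ for the initial segment of $\mP$ of height $\eta$. For passive $\mP$ we let $J_\beta(\mP)$ be the structure obtained by adding $\beta$ further levels to $\mP$ without adding extenders.

In this paper a \emph{mouse} is a countable passive premouse which satisfies $\ZFC^-$, in the language with the extender predicate, and which has an $(\omega,\omega_1,\omega_1+1)$-iteration strategy. As usual, $M_{\omega+1}^{\#}$ is the least sound, active, $(\omega,\omega_1,\omega_1+1)$-iterable premouse with $\omega+1$ Woodin cardinals below the critical point of its last extender. Cutting it at this critical point gives a mouse which satisfies $\ZFC$ and has a measurable cardinal above infinitely many Woodin cardinals. The existence of such a mouse is all we need for Theorem~\ref{main}.

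A \emph{normal tree} is an $\omega$-maximal iteration tree. Its models are wellfounded by definition, but it is \emph{not} required to follow a strategy. We call it \emph{non-dropping} if it has a last model and its main branch does not drop. Other branches are allowed to drop.

Let $\eta$ be a limit cardinal of a premouse $\mP$. A set $A\subset\eta$ \emph{witnesses that $\eta$ is not Woodin} if no $\kappa<\eta$ is $A$-strong up to $\eta$ by means of extenders in $\mP|\eta$. This depends only on $\mP|\eta$ and $A$.

The next statements are standard, see \cite[Sections 2--4 and 6]{St2}. Item 6 is the uniqueness theorem of D.~A.~Martin and Steel \cite{MaS}, in the form of \cite[Theorem 6.10]{St2}.

\begin{Fact}\label{axioms}
Let $\mP$ be a mouse with strategy $\Sigma$. Let $\tU$ be a countable normal tree on $\mP$ with models $\mM_\xi$ and extenders $E_\xi$.
\begin{enumerate}
\item $\mP$ satisfies $\GCH$ and has a wellorder definable without parameters. If $\theta$ is an uncountable cardinal of a premouse $\mQ$, then every bounded subset of $\theta$ in $\mQ$ belongs to $\mQ|\theta$. If $\theta$ is regular and uncountable in $\mP$, then $\mP|\theta$ is a mouse with universe $H_\theta^{\mP}$.

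\item Every real of $\mM_\xi$ belongs to $\mP$. If the branch to $\xi$ does not drop, then the iteration map $\mP\to\mM_\xi$ is elementary. If it drops, then $\mM_\xi$ is not sound, so it is neither a passive model of $\ZFC^-$ nor a proper initial segment of a premouse.

\item If $\zeta<\xi$, then $\mM_\zeta$ and $\mM_\xi$ agree below $\lh(E_\zeta)$, and $\lh(E_\zeta)$ is a cardinal of $\mM_\xi$. For limit $\lambda$ put $\delta(\tU\upharpoonright\lambda)=\sup_{\zeta<\lambda}\lh(E_\zeta)$. The models $\mM_\xi$ with $\xi\ge\lambda$ have a common passive initial segment $\mM(\tU\upharpoonright\lambda)$ of this height.

\item (Comparison) For any two mice there are countable normal trees on them, with last models, such that one of the trees is non-dropping and its last model is an initial segment of the other last model.

\item (Copying) If $\pi:\bar\mP\to\mP$ is elementary, then $\bar\mP$ is a mouse, as witnessed by the pullback strategy $\Sigma^\pi$. If $k:\bar\mP\to\bar\mP^*$ is the iteration map of a countable non-dropping normal tree according to $\Sigma^\pi$, then there are a transitive $\mP^*$ and elementary maps $k^*:\mP\to\mP^*$ and $\pi^*:\bar\mP^*\to\mP^*$ with $\pi^*\circ k=k^*\circ\pi$.

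\item (Uniqueness) If $\tU$ has limit length and $b\ne c$ are cofinal wellfounded branches of $\tU$, then no set in $\mM_b\cap\mM_c$ witnesses that $\delta(\tU)$ is not Woodin.

\item If $\mR$ is an active initial segment of $\mP$ or of a countable $\Sigma$-iterate of $\mP$, and $\mR|\eta$ is a proper initial segment of $\mR$, then every subset of $\eta$ in $L(\mR|\eta)$ belongs to $\mR$.
\end{enumerate}
\end{Fact}

For item 7, iterate the last extender $F$ of $\mR$ and its images through the ordinals. The first ultrapower agrees with $\mR$ below $\lh(F)$, which is one of its cardinals, so it has the same subsets of $\eta$ as $\mR$. All later critical points are above $\eta$. The iteration thus leaves behind an inner model which contains $\mR|\eta$ and has no further subsets of $\eta$.

\section{The model $L(\R)$}

We recall R.~Solovay's theory of $\R^\#$ from \cite{So}. If $\R^\#$ exists, there is a canonical club class of indiscernibles for $L(\R)$ with real parameters. Every element of $L(\R)$ is definable from a real and finitely many indiscernibles. The set $\R^\#$ consists of the formulas with real parameters which hold of increasing tuples of indiscernibles, and we code it as a set of reals in the usual way.

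\begin{Fact}\label{sharp}
A set $t$ of reals is $\R^\#$ if and only if it meets the following two requirements.
\begin{enumerate}
\item[(a)] It satisfies the syntactic conditions on a remarkable Ehrenfeucht--Mostowski blueprint for $L(\R)$ with witnesses among the reals.
\item[(b)] For every countable ordinal $\alpha$, the term model of $t$ generated by the reals and $\alpha$ indiscernibles is wellfounded.
\end{enumerate}
\end{Fact}

Only the form of the conditions in (a) will matter. Each of them says that for all reals $x_1,\dots,x_n$ there is a real $x$ such that an arithmetical statement holds of these reals and of the part of $t$ which has them as parameters.

The next result is due to Woodin and builds on the work of Martin and Steel; see \cite[Chapter 3]{La} and \cite{St3}.

\begin{Fact}\label{trees}
Suppose that $\lambda$ is a limit of Woodin cardinals and that there is a measurable cardinal above $\lambda$. Then $\AD$ holds in $L(\R)$. Moreover, for every $\kappa<\lambda$ there are trees $T$ and $S$ such that $p[T]=\R^\#$ and $p[S]=\R\setminus\R^\#$ hold in every generic extension by a partial order of size at most $\kappa$.
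\end{Fact}

We also need norms for which analytic sets are bounded. The idea comes from \cite{St1}, and we include the short proof.

\begin{Lemma}\label{norm}
Assume $\mathsf{ZF}+\mathsf{DC}+\AD$, and let $\kappa<\Theta$ have uncountable cofinality. Then there are a set of reals $A$ and a surjection $\varphi:A\to\kappa$ which is bounded below $\kappa$ on every analytic subset of $A$.
\end{Lemma}

\begin{proof}
We give a set and its complement the same Wadge rank. Let $D$ have Wadge rank $\kappa$. As $\kappa$ has uncountable cofinality, $D$ is not Wadge reducible to its complement \cite{VW}. So if a set and its complement are both Wadge reducible to $D$, then this set has rank less than $\kappa$. Conversely, by Wadge's lemma every set of rank less than $\kappa$ is Lipschitz reducible to $D$, and so is its complement.

Let $(\ell_s:s\in\R)$ list the Lipschitz functions in such a way that $(s,x)\mapsto\ell_s(x)$ is continuous. Identifying pairs of reals with reals, put
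$$A=\{(s,s'):\ell_s^{-1}[D]=\R\setminus\ell_{s'}^{-1}[D]\},$$
and let $\varphi(s,s')$ be the Wadge rank of $\ell_s^{-1}[D]$. By the first paragraph $\varphi$ maps $A$ onto $\kappa$.

A nonempty analytic $B\subset A$ is the range of a continuous map $w\mapsto(g(w),g'(w))$ defined on $\R$. The set $E=\{(w,x):\ell_{g(w)}(x)\in D\}$ is Wadge reducible to $D$, and $g'$ shows the same for its complement. Thus $E$ has rank less than $\kappa$. Each $\ell_{g(w)}^{-1}[D]$ is a section of $E$, so the rank of $E$ bounds $\varphi$ on $B$.
\end{proof}

\chapter{New reals lie in old analytic sets}

\section{Introduction}

In this chapter we prove Theorem~\ref{covering}. The argument runs as follows. We take a least counterexample and let $\mP$ be the collapse of the parameter-free hull of a level of $M$ in which it is definable. A semigeneric condition guarantees that adding a generic branch through $T$ to this hull adds no countable ordinals. It follows that the branch can be moved into an iterate of $\mP$. We then consider all reals which have a branch in some iterate of $\mP$. Wellfoundedness alone certifies these iterations, so we obtain a $\boldsymbol{\Sigma}^1_2$ set with a code in $M$, and $M$ sees that it is contained in $p[T]$. One of its analytic pieces gives the contradiction.

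\section{The ground model $K$}

Fix a mouse $M$ which satisfies $\ZFC$ and has a measurable cardinal above a Woodin cardinal $\delta_0$. Some extender on the sequence of $M$ is indexed above $\delta_0$. Otherwise $M$ would satisfy $V=L(M|\delta_0)$, which excludes a measurable cardinal above $\delta_0$.

Let $\eta\le\delta_0$ be an uncountable limit cardinal of $M$, and let $\mR$ be the shortest active initial segment of $M$ of height greater than $\eta$. Its universe is that of $J_\xi(M|\eta)$ for a limit ordinal $\xi$. By Fact~\ref{axioms}(7) we get:
\begin{itemize}
\item[$(\ast)$] Every subset of $\eta$ in $L(M|\eta)$ belongs to an initial segment of $M$ of the form $J_\beta(M|\eta)$.
\end{itemize}
In particular $\delta_0$ is Woodin in $L(M|\delta_0)$. So there is a least cardinal $\delta$ of $M$ which is Woodin in $L(M|\delta)$. It is a limit cardinal of $M$, and $\delta\le\delta_0$. We set
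$$K:=L(M|\delta).$$
This is a proper class model of $\ZFC+\CH$ in which $\delta$ is Woodin. By $(\ast)$, both $V_\delta^K$ and $V_\delta^M$ are equal to the universe of $M|\delta$.

Consequently a partial order $\forceP\in M|\delta$ is semiproper in $K$ if and only if it is semiproper in $M$. The two models have the same generic filters $G\subset\forceP$, and $K[G]$ and $M[G]$ have the same reals. Since $M$ is countable and $P(\delta)^K\subset M$, all generic filters considered below can be found in $V$, and we always take them there.

\begin{Definition}
A passive premouse $\mP\models\ZFC^-$ is suitable if
\begin{enumerate}
\item $\mP$ has a largest cardinal, which is uncountable in $\mP$, and
\item for every uncountable limit cardinal $\eta$ of $\mP$ there is a $\beta$ such that $J_\beta(\mP|\eta)$ is a proper initial segment of $\mP$ and contains a witness that $\eta$ is not Woodin.
\end{enumerate}
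\end{Definition}

Suitability is a first order property, so it passes to elementary submodels and to non-dropping iterates.

\begin{Lemma}\label{levels}
If $\theta$ is a successor cardinal of $M$ with $\omega_2^M\le\theta<\delta$, then $M|\theta$ is a suitable mouse.
\end{Lemma}

\begin{proof}
Let $\eta<\theta$ be an uncountable limit cardinal of $M$. By the minimality of $\delta$ and by $(\ast)$, some initial segment $J_\beta(M|\eta)$ of $M$ contains a witness that $\eta$ is not Woodin. This witness belongs to $M|\theta$ by Fact~\ref{axioms}(1). So for the least such $\beta$ the height of $J_\beta(M|\eta)$ is less than $\theta$.
\end{proof}

Note that the definition only restricts the \emph{cardinals} of $\mP$. A suitable mouse can have initial segments with many Woodin cardinals, as long as these are collapsed later. This is why suitability is compatible with determinacy.

\section{Iterates of suitable mice}

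\begin{Lemma}\label{correct}
Let $\mP$ be a suitable mouse with strategy $\Sigma$. Then every countable non-dropping normal tree $\tU$ on $\mP$ is according to $\Sigma$.
\end{Lemma}

\begin{proof}
The last model $\mP^*$ of $\tU$ is suitable. Let $\lambda<\lh(\tU)$ be a limit ordinal, and assume inductively that $\tU\upharpoonright\lambda$ is according to $\Sigma$. Let $b$ be the branch which $\tU$ chooses at $\lambda$, so that $\mM_b=\mM_\lambda$. Put
$$c=\Sigma(\tU\upharpoonright\lambda),\qquad \eta=\delta(\tU\upharpoonright\lambda),\qquad \mN=\mM(\tU\upharpoonright\lambda).$$
We have to show that $b=c$.

The ordinal $\eta$ is a limit of cardinals of $\mP^*$. As $\mP^*$ has a largest cardinal, $\eta$ is less than its height. Thus $\eta$ is a limit cardinal of $\mP^*$, and $\mP^*|\eta=\mN$. By suitability there is a least $\beta$ such that $J_\beta(\mN)$ contains a witness $A$ that $\eta$ is not Woodin, and $J_\beta(\mN)$ is an initial segment of $\mP^*$.

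We check that $J_\beta(\mN)$ is an initial segment of $\mM_b$. This is clear if $\mM_\lambda$ is the last model of $\tU$. Otherwise $\lh(E_\lambda)$ is a cardinal of $\mP^*$ above $\eta$, so $A\in\mP^*|\lh(E_\lambda)$. By the minimality of $\beta$, the height of $J_\beta(\mN)$ is less than $\lh(E_\lambda)$. Below this ordinal $\mM_\lambda$ and $\mP^*$ agree, as required.

So $A\in\mM_b$. By Fact~\ref{axioms}(6) it now suffices to show that $A\in\mM_c$. We split into cases.

\medskip\noindent\textbf{Case 1.} Some extender of $\mM_c$, possibly its last one, is indexed above $\eta$. As $\mM_c$ is a $\Sigma$-iterate of $\mP$ and $A\in L(\mN)$, Fact~\ref{axioms}(7) gives $A\in\mM_c$.

\medskip\noindent\textbf{Case 2.} There is no such extender. Then $\mM_c=J_\xi(\mN)$ for some $\xi$, and we are done if $\xi\ge\beta$. Assume that $\xi<\beta$. Then $\mM_c$ is a proper initial segment of $\mM_b$, so $c$ does not drop by Fact~\ref{axioms}(2). Hence $\mM_c$ is suitable. As for $\mP^*$, it follows that $\eta$ is a limit cardinal of $\mM_c$, and that $\mM_c=J_\xi(\mN)$ contains a witness that $\eta$ is not Woodin. This contradicts the minimality of $\beta$.
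\end{proof}

\begin{Definition}
Let $\mP$ be a mouse and let $\bar T\in\mP$ be a tree on $\omega\times\bar\mu$. Then $B(\mP,\bar T)$ is the set of all reals $z$ such that $z\in p[k(\bar T)]$ for the iteration map $k$ of some countable non-dropping normal tree on $\mP$.
\end{Definition}

The definition does not mention a strategy. Being a code for a countable normal tree on $\mP$, together with its models and maps, is a $\Pi^1_1$ condition. Therefore $B(\mP,\bar T)$ is $\Sigma^1_2$ in any real which codes $(\mP,\bar T)$.

\begin{Lemma}\label{inside}
Let $\mN$ be a suitable mouse, let $\pi:\mP\to\mN$ be elementary, and let $T=\pi(\bar T)$ be a tree on $\omega\times\mu$. Then $B(\mP,\bar T)\cap\mN\subset p[T]$.
\end{Lemma}

\begin{proof}
Let $\Sigma$ be a strategy for $\mN$. Suppose that $z\in\mN$ and that $(z,f)$ is a branch through $k(\bar T)$, where $k:\mP\to\mP^*$ is the iteration map of a countable non-dropping normal tree. By Lemma~\ref{correct} this tree is according to $\Sigma^\pi$. Copying gives a transitive $\mN^*$ and elementary maps $k^*:\mN\to\mN^*$ and $\pi^*:\mP^*\to\mN^*$ with $\pi^*(k(\bar T))=k^*(T)$.

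Now $(z,\pi^*\circ f)$ is a branch through $k^*(T)$, and $z=k^*(z)\in\mN^*$. By absoluteness $\mN^*\models z\in p[k^*(T)]$, and by elementarity $\mN\models z\in p[T]$.
\end{proof}

\section{Hulls with the same countable ordinals}

We regard the first order theory $\Th(\mR)$ of a premouse $\mR$ as a real.

\begin{Lemma}\label{theories}
Let $\mQ$ be a mouse, and let $\mR$ be a proper initial segment of a model $\mM_\xi$ of a countable normal tree on $\mQ$. Then $\Th(\mR)\in\mQ$.
\end{Lemma}

\begin{proof}
We use induction on $\xi$. The theory of $\mR$ is definable over the next level of $\mM_\xi$. If this level is still a proper initial segment of $\mM_\xi$, then $\Th(\mR)\in\mM_\xi$, and so $\Th(\mR)\in\mQ$ by Fact~\ref{axioms}(2).

Otherwise $\mR$ is the longest proper initial segment of $\mM_\xi$. Then $\mM_\xi$ does not satisfy $\ZFC^-$, so the branch to $\xi$ drops in model. The last such drop goes to an initial segment $\mQ^*$ of some $\mM_\zeta$ with $\zeta<\xi$. The branch embedding $\mQ^*\to\mM_\xi$ maps the longest proper initial segment $\mR^*$ of $\mQ^*$ to $\mR$. Thus $\Th(\mR)=\Th(\mR^*)$, and the induction hypothesis applies to $\mR^*$.
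\end{proof}

The next lemma is what makes semiproper forcing manageable.

\begin{Lemma}\label{absorb}
Let $\mN$ be a mouse in which $\omega_1$ exists, and let $Y\prec\mN$ consist of the elements which are definable in $\mN$ without parameters. Suppose that $X\prec\mN$ satisfies
$$X\cap\omega_1^{\mN}=Y\cap\omega_1^{\mN}.$$
Let $\mP$ and $\mQ$ be the transitive collapses of $Y$ and $X$, and let $\sigma:\mP\to\mQ$ be induced by the inclusion $Y\subset X$. Then there are a countable non-dropping normal tree on $\mP$, with iteration map $k:\mP\to\mP^*$, and an elementary $i:\mQ\to\mP^*$ such that $i\circ\sigma=k$.
\end{Lemma}

\begin{proof}
The model $Y$ contains a bijection between $\omega_1^{\mN}$ and the reals of $\mN$. Hence $X$ and $Y$ have the same reals, and so do $\mP$ and $\mQ$. Let $t=\Th(\mP)=\Th(\mQ)$. Every element of $\mP$ is definable in $\mP$ without parameters, so $t\notin\mP$ by Tarski's theorem. Therefore also $t\notin\mQ$.

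Both $\mP$ and $\mQ$ are mice, and we compare them. One of the two trees is non-dropping, and its last model $\mR$ is an initial segment of the other last model. We have $\Th(\mR)=t$. If $\mR$ were a proper initial segment, Lemma~\ref{theories} would put $t$ into $\mP$ or into $\mQ$. So the two trees have the same last model $\mP^*=\mR$. It is a passive model of $\ZFC^-$, hence both trees are non-dropping by Fact~\ref{axioms}(2).

Let $k:\mP\to\mP^*$ and $i:\mQ\to\mP^*$ be the iteration maps. The elementary maps $k$ and $i\circ\sigma$ agree on definable elements, so they are equal.
\end{proof}

\section{Proof of the covering theorem}

\begin{proof}[Proof of Theorem~\ref{covering}]
Assume that the theorem fails. Then there are a semiproper $\forceP\in M|\delta$, a tree $T\in M$ on some $\omega\times\mu$, a condition $r$ and names $\dot y,\dot f$ such that the following holds in $M$:
\begin{itemize}
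\item[$(\dagger)$] $r$ forces that $(\dot y,\dot f)$ is a branch through $T$, and $r\Vdash\dot y\notin p[U]$ for every tree $U$ on $\omega\times\omega$ with $p[U]\subset p[T]$.
\end{itemize}
At most $|\forceP|+\aleph_0$ ordinals are forced by extensions of $r$ to be values of $\dot f$. Restrict $T$ to these ordinals and collapse them. This can only shrink $p[T]$, so $(\dagger)$ is preserved. We may therefore assume that $\mu$, $T$, $\dot y$ and $\dot f$ belong to $M|\delta$.

Work in $M$. Choose a regular $\lambda$ with $\omega_1<\lambda<\delta$ such that $H_\lambda$ contains all these objects and some club $C\subset[H_\lambda]^\omega$ witnesses the semiproperness of $\forceP$. Put $\mN=M|\lambda^+$. This is a suitable mouse by Lemma~\ref{levels}, and $C\in\mN$ by $\GCH$. As $\lambda$ is the largest cardinal of $\mN$, it is definable there. The properties which we have required of
$$(\forceP,\mu,T,r,\dot y,\dot f,C)$$
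are absolute between $M$ and $\mN$. Replacing this tuple by the least one with these properties in the wellorder of $\mN$, we may assume that it is definable in $\mN$ without parameters.

Let $Y\prec\mN$ consist of the elements definable without parameters. Let $\pi:\mP\to\mN$ be the inverse of its collapse, and let $\pi(\bar T)=T$. The set $Y$ is countable in $M$, so some real $a\in M$ codes $(\mP,\bar T)$. Since $C\in Y$, the model $Y_0=Y\cap H_\lambda$ belongs to $C$. Pick a $(Y_0,\forceP)$-semigeneric $q\le r$.

Now work in $V$. Let $G$ be an $M$-generic filter containing $q$, and put $y=\dot y^G$ and $f=\dot f^G$. Let $X\prec\mN$ consist of the elements which are definable in $\mN$ from $f\upharpoonright n$ for some $n<\omega$. We claim that
$$X\cap\omega_1^M=Y\cap\omega_1^M.$$
Indeed, every $\alpha\in X\cap\omega_1^M$ is of the form $h(f\upharpoonright n)$ for a function $h:\mu^n\to\omega_1^M$ which is definable in $\mN$ without parameters. Then $h\in Y_0$, so $Y_0$ contains a name for a countable ordinal which $r$ forces to equal $h(\dot f\upharpoonright n)$. As $q$ is semigeneric, $\alpha\in Y_0$.

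Thus Lemma~\ref{absorb} applies. Let $k$ and $i$ be the maps it provides, and let $\rho:X\to\mQ$ be the collapse. We have $i(\rho(T))=k(\bar T)$, so $(y,i\circ\rho\circ f)$ is a branch through $k(\bar T)$. This shows that
$$y\in B:=B(\mP,\bar T).$$

The set $B$ is $\Sigma^1_2(a)$, and $K[G]$ is an inner model containing $a$ and $y$. By Shoenfield absoluteness, $y\in B$ holds in $K[G]$. For an ordinal $\alpha$, let $S_\alpha\in L[a]$ be the Shoenfield tree for $B$ restricted to ordinals below $\alpha$. Then $p[S_\alpha]\subset B$ for all $\alpha$, and $y\in p[S_\alpha]$ for some
$$\alpha<\omega_1^{K[G]}=\omega_1^K.$$
This $S_\alpha$ is countable in $K$. By renaming its second coordinates in $K$, we obtain a tree $U$ on $\omega\times\omega$ with $y\in p[U]\subset B$. We have $U\in M$, because $K$ and $M$ have the same reals.

Every real of $M$ belongs to $\mN$, so Lemma~\ref{inside} gives $M\models p[U]\subset p[T]$. But $r\in G$ and $y\in p[U]$, which contradicts $(\dagger)$.
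\end{proof}

\chapter{$\NS$ saturated and $\Theta^{L(\R)}<\omega_2$}

The goal of this chapter is Theorem~\ref{main}. From now on $M$ is a mouse which satisfies $\ZFC$ and has a measurable cardinal above infinitely many Woodin cardinals. We define $\delta$ and $K=L(M|\delta)$ as before. The two models have different tasks. We force over $K$, where $\delta$ is Woodin, and we use the trees of $M$ to compute $\R^\#$ in the extension.

\begin{Definition}
A generic extension $W$ of $K$ is locally semiproper if every real of $W$ belongs to $K[g]$ for some $g\in W$ which is $K$-generic for a partial order in $M|\delta$ that is semiproper in $K$.
\end{Definition}

Such an extension preserves $\omega_1$, as a collapse of $\omega_1^K$ would be coded by a real. In the next two sections $W$ is an arbitrary locally semiproper extension of $K$.

\section{The sharp of the reals}

Apply Fact~\ref{trees} in $M$ with $\kappa=\delta$, and let $T,S\in M$ be the resulting trees. Put
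$$t_K=p[T]\cap K,\qquad t_W=p[T]\cap W.$$
The set $t_K=(\R^\#)^M$ belongs to $M|\delta$. Since $K$ and $M$ have the same reals, Fact~\ref{sharp} shows that $t_K=(\R^\#)^K$. It contains the sentence $\AD$, so $L(\R)^K\models\AD$.

Let $\mathcal A$ be the set of trees $U\in M$ on $\omega\times\omega$ such that $M\models p[U]\subset p[T]$. Then $\mathcal A\in M|\delta$. So $\mathcal A$ belongs to $K$ and has size at most $\aleph_1$ there.

\begin{Lemma}\label{union}
We have $t_W=\bigcup_{U\in\mathcal A}p[U]\cap W$. In particular $t_W\in W$.
\end{Lemma}

\begin{proof}
Let $y\in W$ be a real. Then $y\in M[g]$ for a filter $g$ which is generic for a semiproper partial order in $M|\delta$. If $y\in p[T]$, then Theorem~\ref{covering} gives a $U\in\mathcal A$ with $y\in p[U]$.

Conversely, let $y\in p[U]$ with $U\in\mathcal A$. In $M$ we have $p[U]\cap p[S]=\emptyset$, and this is absolute. So $y\notin p[S]$. As $T$ and $S$ project to complements in $M[g]$, we get $y\in p[T]$.
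\end{proof}

\begin{Lemma}\label{issharp}
In $W$, $\R^\#$ exists and is equal to $t_W$.
\end{Lemma}

\begin{proof}
We verify the requirements of Fact~\ref{sharp} in $W$. Any countable sequence of reals in $W$ is coded by one real. It therefore lies in a model $M[g]$, with $g$ as in the definition of local semiproperness. All reals of $M[g]$ belong to $W$, and $t_W\cap M[g]=(\R^\#)^{M[g]}$.

An instance of a condition in (a) involves finitely many reals. It has a witness in such an $M[g]$, and this witness works in $W$. A failure of (b) consists of a countable ordinal and an infinite descending sequence of terms with real parameters. These data are coded by a real. They would thus lie in some $M[g]$ and contradict (b) for $(\R^\#)^{M[g]}$.
\end{proof}

\begin{Lemma}\label{borel}
In $W$, every set of reals in $L(\R)$ is a union of $\aleph_1$ Borel sets.
\end{Lemma}

\begin{proof}
Such a set is definable in $L(\R)$ from a real and finitely many indiscernibles, so it is a continuous preimage of $\R^\#$. By Lemmas~\ref{union} and~\ref{issharp} it is a union of $\aleph_1$ analytic sets. Every analytic set is a union of $\aleph_1$ Borel sets.
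\end{proof}

\section{The embedding of $L(\R)$}

Let $(c_\alpha)_{\alpha\in\mathrm{Ord}}$ and $(d_\alpha)_{\alpha\in\mathrm{Ord}}$ be the increasing enumerations of the indiscernibles of $L(\R)^K$ and of $L(\R)^W$. Since $t_K\subset t_W$, we obtain an elementary embedding $j:L(\R)^K\to L(\R)^W$ by setting
$$j\bigl(\tau^{L(\R)^K}(x,c_{\alpha_1},\dots,c_{\alpha_n})\bigr)=\tau^{L(\R)^W}(x,d_{\alpha_1},\dots,d_{\alpha_n})$$
for definable terms $\tau$ and reals $x\in K$. It fixes all reals of $K$. By considering the functions $x\mapsto\tau(x,c_{\alpha_1},\dots,c_{\alpha_n})$ we see:
\begin{itemize}
\item[$(\ddagger)$] Every element of $L(\R)^W$ has the form $j(F)(y)$, where $F\in L(\R)^K$ is a function on the reals and $y\in W$ is a real.
\end{itemize}

\begin{Lemma}\label{jcover}
Let $A\in L(\R)^K$ be a set of reals and let $y\in j(A)$. Then $y\in j(B)$ for some $B\subset A$ which is analytic in $K$.
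\end{Lemma}

\begin{proof}
Write $A$ as the set of $x$ such that $L(\R)^K\models\psi(x,z,c_{\alpha_1},\dots,c_{\alpha_n})$, where $z\in K$ is a real and $\alpha_1<\dots<\alpha_n$. Let $e$ be the continuous function which sends $x$ to the code of the formula $\psi$ with real parameters $x$ and $z$. Then $A=e^{-1}[t_K]$ holds in $K$, and $j(A)=e^{-1}[t_W]$ holds in $W$.

By Lemma~\ref{union} there is a $U\in\mathcal A$ with $e(y)\in p[U]$. Let $B$ be $e^{-1}[p[U]]$ as computed in $K$. Then $B\subset A$. The set $j(B)$ has the same definition in $W$, so it contains $y$.
\end{proof}

\begin{thm}\label{embedding}
For every locally semiproper extension $W$ of $K$, the embedding $j:L(\R)^K\to L(\R)^W$ is the identity on the ordinals.
\end{thm}

\begin{proof}
Let $\Theta$ be computed in $L(\R)^K$. We show first that $j$ fixes every ordinal below $\Theta$. Assume that $\kappa<\Theta$ is least with $j(\kappa)>\kappa$. Then $\kappa$ is a limit ordinal. It has uncountable cofinality in $L(\R)^K$, since $j$ would fix a cofinal $\omega$-sequence in $\kappa$.

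Let $\varphi:A\to\kappa$ be given by Lemma~\ref{norm} in $L(\R)^K$. As $j(\varphi)$ maps $j(A)$ onto $j(\kappa)$, there is a $y\in j(A)$ with $j(\varphi)(y)=\kappa$. By Lemma~\ref{jcover} there is an analytic $B\subset A$ in $K$ with $y\in j(B)$. Let $\xi<\kappa$ bound $\varphi$ on $B$. Elementarity gives
$$\kappa=j(\varphi)(y)\le j(\xi)=\xi,$$
which is a contradiction.

Now let $\eta$ be any ordinal. By $(\ddagger)$ we can write $\eta=j(F)(y)$, where $F\in L(\R)^K$ maps the reals into the ordinals. The range of $F$ has some order type $\kappa<\Theta$. Let $h$ be its increasing enumeration. Then $\eta=j(h)(\xi)$ for some $\xi<j(\kappa)=\kappa$. As $j(\xi)=\xi$, we get $\eta=j(h(\xi))$. So $j$ maps the ordinals onto the ordinals. It preserves their order, hence it is the identity on them.
\end{proof}

\section{The final model. Open Questions.}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ be obtained by cutting $M_{\omega+1}^{\#}$ at the critical point of its last extender, and let $\delta$ and $K$ be as above. Since $\delta$ is Woodin in $K$, we can apply Theorem~\ref{shelah} there. Let $H$ be a Cohen subset of $\delta$ over $K$, let $G\subset\forceP_\delta$ be generic over $K[H]$, and put
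$$W=K[H][G].$$
This is a semiproper extension of $K$ in which $\NS$ is saturated and $\omega_2=\delta$.

Every real of $W$ belongs to $K[H][G\upharpoonright\gamma]$ for some $\gamma<\delta$. As $H$ does not change $V_\delta$, the forcing $\forceP_\gamma$ and a name for this real belong to $M|\delta$, and $\forceP_\gamma$ is semiproper in $K$. So the real lies in $K[G\upharpoonright\gamma]$, and $W$ is locally semiproper.

Theorem~\ref{embedding} gives item 2. Since $L(\R)^K\models\AD$, item 1 follows. The embedding $j$ fixes $\Theta$, and $K$ satisfies $\CH$. Hence
$$(\bdelta^1_2)^W<\Theta^{L(\R)^W}=\Theta^{L(\R)^K}\le\omega_2^K<\delta=\omega_2^W.$$
Together with Lemma~\ref{borel} this proves item 3.
\end{proof}

We close with some remarks. The embedding $j$ also shows that every projective ordinal $\bdelta^1_n$ has the same value in $W$ as in $K$. Moreover, the analysis of $L(\R)^W$ used nothing about the sealing forcings beyond their semiproperness and their size. It applies without change when further semiproper forcings of size less than $\delta$ are interleaved with Shelah's iteration, in the manner of \cite[Chapter 3]{Ho}.

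Some restriction on the size of the forcing is necessary. If we run Shelah's iteration over $M$ up to its least Woodin cardinal $\delta_0$, then a measurable cardinal survives, and Woodin's theorem gives $\bdelta^1_2=\omega_2=\delta_0$. So a proper initial segment of that iteration already increases $\bdelta^1_2$. Woodin's theorem also shows that $P(\omega_1)^\#$ does not exist in our model $W$, although $\R^\#$ does.

Semiproperness entered the proof of Theorem~\ref{covering} because we needed a semigeneric condition for one particular hull. Preservation of stationary sets does not obviously provide one.

\begin{Question}
Does Theorem~\ref{covering} hold for all partial orders in $M|\delta$ which preserve stationary subsets of $\omega_1$?
\end{Question}

By Theorem~\ref{main}, a proof that saturation refutes $\CH$ cannot proceed by finding long prewellorders in $L(\R)$, even under $\AD^{L(\R)}$. The next natural level of definability allows subsets of $\omega_1$ as parameters, and our argument does not reach it. A model of saturation and $\CH$ would give a positive answer to the following.

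\begin{Question}
Can $\NS$ be saturated while no prewellorder of the reals of length $\omega_2$ is definable with parameters over $H(\omega_2)$?
\end{Question}

\end{document}
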